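\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,esint}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\TT}{\mathcal T}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dxdt}{\,\mathrm{d}x\,\mathrm{d}t}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The critical exponent for comparison for the PME]{The critical exponent for the comparison principle for the porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
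We show that the comparison principle for nonnegative finite energy solutions of $u_t=\Delta u^m$, $m>1$, holds in every bounded open subset of $\R^{n+1}$, $n\ge2$, if and only if $m\le(5+4\sqrt2)/7$. For every larger $m$ we construct two different solutions of finite energy which are continuous up to the boundary and agree on the whole boundary.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about nonnegative solutions of the porous medium equation (PME)
\begin{equation}\label{eq:pme}
\frac{\partial u}{\partial t}-\Delta u^m=0\,,\qquad m>1\,.
\end{equation}
Here $u$ may be thought of as the density of a gas seeping through a porous material. The diffusivity $mu^{m-1}$ vanishes together with the density, and as a result disturbances travel at finite speed. The general theory is presented in \cite{DasK} and \cite{V}.

A potential theory for \eqref{eq:pme} calls for a comparison principle in arbitrary bounded open sets $E\subset\R^{n+1}$: solutions which are ordered on $\partial E$ should be ordered in $E$. For the heat equation and the $p$-parabolic equation this reduces to the case of cylinders, because adding a constant makes the boundary inequality strict. The Perron method for these equations rests on this observation, see \cite{KL,AP}. No such reduction is available for the PME.

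Several substitutes are known. Abdulla \cite{Ab} proved comparison under H\"older type conditions on $\partial E$. Avelin and Lukkari \cite{AL} considered general open sets, and functions of \emph{finite energy}, that is, with
\[
\int_E|\nabla u^m|^2\dxdt<\infty\,.
\]
Their theorem compares a solution with a supersolution, provided that the supersolution is \emph{strictly positive} on the boundary. Bj\"orn, Bj\"orn, Gianazza and Siljander \cite{BBGS} need no energy bound, but they assume that the inequality on the boundary is strict. They single out the nonstrict principle in general domains as a major problem. The related question of resolutivity in general domains was raised in \cite{KLL}.

We decide exactly when the positivity assumption of \cite{AL} can be dropped, in all dimensions $n\ge2$. The answer depends on the position of $m$ relative to
\[
m_*=\frac{5+4\sqrt2}{7}=1.5224\ldots\,,
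\]
the positive root of $7m^2-10m-1$. \emph{For $1<m\le m_*$, the comparison principle for finite energy solutions holds in every bounded open set. For every $m>m_*$ it is false.}

The first statement is Theorem~\ref{thm:comparison}. It covers sub- and supersolutions, and only the subsolution needs to have finite energy. The second is Theorem~\ref{thm:example}, which provides two different continuous solutions of finite energy with the same values on all of $\partial E$. Thus even uniqueness for the Dirichlet problem fails in the natural energy class, for instance for the Boussinesq equation $m=2$. The comparison principle is proved also for $n=1$. The counterexample uses two space variables, and we do not determine the critical exponent on the line.

For the comparison principle we start from a discovery of Chmaycem, Jazar and Monneau \cite{CJM,M}: when $m<2$, certain integrals of the form $\int|u^\theta-v^\theta|^p\dx$ decrease along pairs of solutions. In a general open set the integrand has to be cut off near the diagonal $u=v$, and this creates an error. If $\theta p=m+1$, the error is controlled by the energy. The algebraic inequality behind the monotonicity holds for our choice of $\theta$ and $p$ when $m\le m_*$.

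The counterexample comes from an instability. We linearize the equation at the classical solution which blows up like $(|x|^2/(1-t))^{1/(m-1)}$ in the plane. In logarithmic variables the result is the heat equation, and a Gaussian lower bound shows that perturbations are amplified enough for our purposes when $m>m_*$. We use the instability to build a device whose input is supplied by finitely many smaller copies of the same device. The resulting feedback map has two fixed points, and each of them generates a solution. The copies run on widely separated time scales. This allows us to pack their outputs densely, which is what makes it possible to reach the exponent $m_*$. Assembling a compactly supported solution from infinitely many rescaled pieces is in the spirit of Scheffer's construction for the Euler equations \cite{S}.

Section~\ref{sec:weak} collects the facts about weak sub- and supersolutions and about the Cauchy problem that we need. The comparison principle is proved in Section~\ref{sec:comp}. Section~\ref{sec:amp} treats the instability, and Section~\ref{sec:example} contains the counterexample.

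\section{Weak subsolutions and supersolutions}\label{sec:weak}

Gradients and divergences are taken in the space variables.

\begin{definition}
Let $E\subset\R^{n+1}$ be open. A function $u\ge0$ is a \emph{weak supersolution} of \eqref{eq:pme} in $E$ if $u^m$ and $\nabla u^m$ belong to $L^2_{loc}(E)$ and
\[
\int_E-u\varphi_t+\nabla u^m\cdot\nabla\varphi\dxdt\ge0
\]
for all nonnegative $\varphi\in C_0^\infty(E)$. The opposite inequality defines \emph{weak subsolutions}, and equality defines \emph{weak solutions}.
\end{definition}

These are local notions. If $u$ is continuous, $\nabla u^m\in L^2_{loc}$, and $u$ is a weak solution on both sides of a hyperplane $\{t=t_0\}$, then a cutoff in time shows that $u$ is a weak solution across the hyperplane.

The following chain rule is standard, cf.\ \cite{AltL}.

\begin{lemma}\label{lem:chain}
Let $\phi:[0,\infty)\to[0,\infty)$ be bounded and monotone, suppose that $s\mapsto\phi(s^{1/m})$ is Lipschitz continuous, and let $\Phi(s)=\int_0^s\phi$. If $u$ is a weak subsolution, then
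\[
\partial_t\Phi(u)\le\dv\big(\phi(u)\nabla u^m\big)-\nabla\phi(u)\cdot\nabla u^m
\]
in the sense of distributions. Weak supersolutions satisfy the opposite inequality.
\end{lemma}

\begin{proof}
Let $0\le\varphi\in C_0^\infty(E)$. For small $h\neq0$ of either sign, the average $\psi_h(t)=h^{-1}\int_{t-h}^t\phi(u)\varphi\,\mathrm d\tau$ is an admissible nonnegative test function, and
\[
-\int u\,\partial_t\psi_h\dxdt=\int\frac{u(t+h)-u(t)}{h}\,\phi(u(t))\,\varphi(t)\dxdt\,.
\]
Since $\Phi$ is convex or concave, the right hand side is at least
\[
\int\frac{\Phi(u(t+h))-\Phi(u(t))}{h}\,\varphi(t)\dxdt
\]
for one sign of $h$, and at most this quantity for the other sign. Use the first sign for subsolutions and the second for supersolutions, and let $h\to0$.
\end{proof}

Approximating $\chi_{(\sigma,\infty)}$ and $\chi_{[0,\sigma)}$ by monotone functions $\phi$, we see that $\max(u,\sigma)$ is a weak subsolution if $u$ is, and that $\min(v,\sigma)$ is a weak supersolution if $v$ is.

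For $1<m\le m_*$ we put
\begin{equation}\label{eq:exponents}
\theta=\frac{3-m}{2}\,,\qquad k=\frac{m-1}{\theta}\,.
\end{equation}
Then
\begin{equation}\label{eq:relations}
\frac{1-\theta}{\theta}=\frac k2\,,\qquad \frac m\theta=1+\frac{3k}2\,,\qquad 2k^2-1=\frac{7m^2-10m-1}{(3-m)^2}\le0\,.
\end{equation}
In particular $0<k<1$.

\begin{lemma}\label{lem:power}
Let $1<m\le m_*$. If $v$ is a bounded weak supersolution and $V=v^\theta$, then $\nabla V\in L^2_{loc}$, $V^{k-1}|\nabla V|^2\in L^1_{loc}$, and
\begin{equation}\label{eq:power}
\frac1m\,\partial_tV\ge\dv(V^k\nabla V)+\frac k2V^{k-1}|\nabla V|^2\,.
\end{equation}
The last term is understood to be zero where $V=0$. If $u$ is a bounded weak subsolution with $\inf u>0$, then $u^\theta$ has the same integrability and satisfies the opposite inequality.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:chain} with $\phi_\sigma(s)=\theta\max(s,\sigma)^{\theta-1}$. For the subsolution it is enough to take $\sigma=\inf u$. For the supersolution, write $V_\sigma=\max(v,\sigma)^\theta$. The lemma gives
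\[
\partial_t\Phi_\sigma(v)-\Delta\Big(\frac{m}{k+1}V_\sigma^{k+1}+\theta\sigma^{\theta-1}\min(v,\sigma)^m\Big)\ge\frac{mk}{2}V_\sigma^{k-1}|\nabla V_\sigma|^2\,.
\]
As $\sigma\to0$, the left hand side tends to $\partial_tV-\frac m{k+1}\Delta V^{k+1}$ in the sense of distributions. Hence the right hand side is bounded in $L^1_{loc}$. Since $k<1$ and $V$ is bounded, $\nabla V_\sigma$ is bounded in $L^2_{loc}$. Thus $\nabla V\in L^2_{loc}$ and $\nabla V_\sigma=\chi_{\{v>\sigma\}}\nabla V$. The remaining claims follow by monotone convergence.
\end{proof}

Now let $m>1$ be arbitrary. For a bounded, compactly supported $f\ge0$, we denote by $S_tf$ the solution at time $t$ of the Cauchy problem in $\R^n$ with initial values $f$. Besides the comparison principle in cylinders, we use the following classical facts. They can all be found in \cite{V}; see also \cite{DB} for (S3) and \cite{DK} for (S5).

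\begin{enumerate}
\item[(S1)] $S_t$ preserves order and integrals, and it is a contraction in $L^1$. Further, $S_tf\le\sup f$ and $\int_0^\infty\!\int|\nabla(S_tf)^m|^2\dxdt<\infty$.
\item[(S2)] If $f\le A$ and $f=0$ in $B(x,r)$, then $S_tf(x)=0$ for $t\le c(n,m)A^{1-m}r^2$.
\item[(S3)] Uniformly bounded weak solutions are locally equicontinuous. This holds up to the initial time if the initial values are equicontinuous.
\item[(S4)] As long as $S_tf$ and $S_tg$ are supported in a ball $B$, the norm of their difference in $H^{-1}(B)$ is nonincreasing in $t$.
\item[(S5)] Two nonnegative continuous distributional solutions in $\R^n\times(0,T)$ with the same initial trace coincide.
\end{enumerate}

We also need to solve the Dirichlet problem in a shrinking ellipsoid.

\begin{lemma}\label{lem:cone}
Let $L$ be an invertible matrix, let $A,R,c>0$, and set
\[
\mathcal C=\{(x,t):t>0,\ |Lx|<R-ct\}\,.
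\]
To each continuous $f$ with $0\le f\le A$ and support in $\{|Lx|\le R/2\}$ one can assign a continuous function $w_f:\R^n\times[0,\infty)\to[0,A]$ of finite energy with the following properties. It is a weak solution in $\mathcal C$, it vanishes where $|Lx|\ge R-ct$, and $w_f(\cdot,0)=f$. For each $t$, the map $f\mapsto w_f(\cdot,t)$ preserves order and is a contraction in $L^1$.
\end{lemma}

\begin{proof}
For $0<\delta<1$, let $w_\delta$ be the classical solution in $\mathcal C$ with initial values $f+\delta$ and lateral values $\delta$. It exists by \cite[Chapter~V]{LSU}, since the substitution $x=(R-ct)y$ turns each truncated cone into a cylinder, and the a priori bounds $\delta\le w_\delta\le A+\delta$ make the equation uniformly parabolic.

If two such solutions satisfy $w\le\tilde w$ on the lateral boundary, then Kato's inequality shows that $\int(w-\tilde w)_+\dx$ is nonincreasing in time. The motion of the boundary contributes nothing, because the integrand vanishes there. Hence $w_\delta$ decreases to a limit $w_f$ as $\delta\downarrow0$, and the last assertion of the lemma holds. Multiplying the equation by $w_\delta^m-\delta^m$, we find in the same way that
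\[
\int_{\mathcal C}|\nabla w_\delta^m|^2\dxdt\le(A+1)^{m+1}\big|\{|Lx|<R\}\big|\,.
\]
Thus $w_f$ is a weak solution of finite energy. By (S3) it is continuous in $\mathcal C$ and up to the interior of the base.

For a unit vector $e$, let $d=R-ct-e\cdot Lx+\delta$ and $B=(C\sqrt d)^{1/m}$. In $\mathcal C$ we have $\delta\le d\le2R+1$ and
\[
B_t-\Delta B^m=-\frac{c}{2m}C^{1/m}d^{\frac1{2m}-1}+\frac C4|L^Te|^2d^{-3/2}\,.
\]
For a large $C$ independent of $\delta$ and $e$, this is nonnegative, $B\ge\delta$, and $B(\cdot,0)\ge A+1$ on the support of $f$. Therefore $w_\delta\le B$, and
\[
w_f^m\le C\sqrt{R-ct-|Lx|}\quad\text{in }\mathcal C\,.
\]
It follows that the extension of $w_f$ by zero is continuous and has finite energy.
\end{proof}

\section{A comparison principle}\label{sec:comp}

In this section $1<m\le m_*$ and $n\ge1$. With $k$ as in \eqref{eq:exponents}, let
\[
c=\frac{k}{2(1+2k)}\,,\qquad q(r,d)=1-cd-\frac{(1+r^k)^2\,r^{1-k}}{4(r+cd)}
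\]
for $0\le r<1$ and $0<d\le1$. The first inequality of the next lemma is the algebraic content of the contraction property of \cite{CJM} for our exponents.

\begin{lemma}\label{lem:algebra}
We have $q(r,1-r)\ge0$ and $d^{2k}q(r,d)\ge-c^{-k}$.
\end{lemma}

\begin{proof}
The second inequality follows from $q(r,d)\ge-(r+cd)^{-k}\ge-(cd)^{-k}$. For the first, note that
\begin{align*}
\big(1-c(1-r)\big)\big(r+c(1-r)\big)&=r+c(1-c)(1-r)^2\,,\\
\tfrac14(1+r^k)^2r^{1-k}&=r+\tfrac14(1-r^k)^2r^{1-k}\,.
\end{align*}
We may assume that $r=e^{-2\xi}$ with $\xi>0$. By the convexity of $\sinh$,
\[
\frac{(1-r^k)^2r^{1-k}}{(1-r)^2}=\frac{\sinh^2k\xi}{\sinh^2\xi}\le k^2\,.
\]
It remains to observe that, by \eqref{eq:relations},
\[
4c(1-c)-k^2=\frac{2k(1+k)(1-2k^2)}{(1+2k)^2}\ge0\,.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:comparison}
Let $1<m\le m_*$, let $E\subset\R^{n+1}$ be a bounded open set, and let $T\in(-\infty,\infty]$. Let $u$ be a bounded weak subsolution in $E$ with $\nabla u^m\in L^2(E)$, and let $v$ be a weak supersolution in $E$. Suppose that
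\[
\limsup_{E\ni z\to z_0}u(z)\le\liminf_{E\ni z\to z_0}v(z)\quad\text{for all }z_0\in\partial E\cap\{t<T\}\,.
\]
Then $u\le v$ almost everywhere in $E\cap\{t<T\}$.
\end{theorem}

\begin{proof}
Replacing $v$ by $\min(v,1+\sup u)$, we may assume that $v$ is bounded. Fix $\delta>0$ and put
\[
U=\max(u^\theta,\delta/2)\,,\qquad V=v^\theta\,,\qquad w=U-V\,.
\]
The set $E_\delta=\{w>\delta\}$ equals $\{u^\theta-v^\theta>\delta\}$, and $U=u^\theta$ there. By the boundary condition, $E_\delta\cap\{t\le T'\}$ has compact closure in $E$ for every $T'<T$.

Lemma~\ref{lem:power} gives $m^{-1}w_t\le\dv F+f$, where
\[
F=U^k\nabla U-V^k\nabla V\,,\qquad f=\frac k2\big(U^{k-1}|\nabla U|^2-V^{k-1}|\nabla V|^2\big)\,.
\]
Here $w$ is bounded, $\nabla w$ and $F$ belong to $L^2_{loc}$, and $f\in L^1_{loc}$. Let
\[
H(s)=(s-\delta)_+^p\,,\qquad p=2+2k\,.
\]
This function is nondecreasing and of class $C^2$. We mollify the inequality for $w$ in space and time, multiply by $H'$ of the mollified function, and pass to the limit. The result is
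\begin{equation}\label{eq:H}
\frac1m\,\partial_tH(w)\le\dv\big(H'(w)F\big)-\mathcal D\,,\qquad \mathcal D=H''(w)\nabla w\cdot F-H'(w)f\,.
\end{equation}

Outside $E_\delta$ we have $\mathcal D=0$. In $E_\delta$, write $r=V/U$ and $d=(w-\delta)/U$. Then $H''(w)=p(p-1)(Ud)^{2k}$ and $\frac k2H'(w)=cUd\,H''(w)$, so that
\[
\mathcal D=H''(w)U^k\Big[(1-cd)|\nabla U|^2-(1+r^k)\nabla U\cdot\nabla V+r^{k-1}(r+cd)|\nabla V|^2\Big]\,.
\]
Minimizing over $\nabla V$ shows that the bracket is at least $q(r,d)|\nabla U|^2$. This is also true almost everywhere on $\{V=0\}$, where the terms containing $\nabla V$ vanish. By \eqref{eq:relations} we have $U^{3k}|\nabla U|^2=(\theta/m)^2|\nabla u^m|^2$ in $E_\delta$. Therefore
\begin{equation}\label{eq:D}
\mathcal D\ge-C(m)\,\omega_\delta\,|\nabla u^m|^2\,,\qquad \omega_\delta=\chi_{E_\delta}\,d^{2k}\max\big(-q(r,d),0\big)\,.
\end{equation}
Lemma~\ref{lem:algebra} shows that $0\le\omega_\delta\le c^{-k}$. It also shows that $\omega_\delta\to0$ pointwise as $\delta\to0$. Indeed, at a point where $u>v$ the number $r=(v/u)^\theta$ does not depend on $\delta$, while $d\to1-r$.

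Let $\eta=\eta(t)\ge0$ be smooth and nonincreasing, and zero for $t\ge T'$, where $T'<T$. The functions $\eta H(w)$, $\eta H'(w)$ and $\eta\mathcal D$ have compact support in $E$, so we may test \eqref{eq:H} with $\eta$. Together with \eqref{eq:D} this gives
\[
\int_E|\eta'|\,(u^\theta-v^\theta-\delta)_+^p\dxdt\le C\int_E\eta\,\omega_\delta\,|\nabla u^m|^2\dxdt\,.
\]
As $\delta\to0$, the right hand side tends to zero by dominated convergence. Thus $u\le v$ almost everywhere on $\{\eta'\ne0\}$, and the theorem follows since $\eta$ was arbitrary.
\end{proof}

\section{Amplification of perturbations}\label{sec:amp}

From now on $n\ge2$ and $m>m_*$. We write $x=(x',x'')\in\R^2\times\R^{n-2}$, and the variable $x''$ is to be ignored if $n=2$. The constant
\[
\kappa=2^{-n-2}
\]
will appear as a packing density in the next section.

In the following lemma a signal of size $\lambda$ is weakened by the factor $\kappa/G$ and spread over a set $D$. The equation then returns it on a set $\OO$ with a gain. Condition \eqref{eq:volume} is what will keep the energy finite.

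\begin{lemma}\label{lem:amp}
There exist numbers $G\ge2$, $T>0$ and $0<\lambda_-<\lambda_+$, a finite union $D$ of unit lattice cubes, an open ellipsoid $\OO$, and a bounded, compactly supported function $g\ge0$, such that
\begin{equation}\label{eq:volume}
|D|\le G^{m+1}|\OO|\,,
\end{equation}
and such that the nondecreasing function
\[
\psi(\lambda)=\fint_\OO S_Tg_\lambda\dx\,,\qquad g_\lambda=g+\frac{\kappa\lambda}{G}\chi_D\,,\qquad\lambda\ge0\,,
\]
satisfies $\psi(\lambda_-)<\lambda_-$ and $\psi(\lambda_+)>\lambda_+$.
\end{lemma}

\begin{proof}
\emph{Step 1: the background solution.} Let $\nu=(m-1)/(4m)$. A direct computation shows that
\[
b(x,t)=\Big(\frac{\nu\,|x'|^2}{m(1-t)}\Big)^{\frac1{m-1}}
\]
solves \eqref{eq:pme} for $t<1$. The linearization of the equation at $b$ is given by the operator
\[
\mathcal L\zeta=\zeta_t-\Delta(mb^{m-1}\zeta)=\zeta_t-\frac{\nu}{1-t}\,\Delta(|x'|^2\zeta)\,.
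\]
If $\zeta=|x'|^{-2}Z(y,x'',s)$ with $y=\log|x'|$ and $s=-\log(1-t)$, then
\begin{equation}\label{eq:linear}
(1-t)|x'|^2\mathcal L\zeta=Z_s-\nu Z_{yy}-\nu|x'|^2\Delta_{x''}Z\,.
\end{equation}
Fix a smooth function $\Gamma_0\not\equiv0$ with $0\le\Gamma_0\le1$ and support in $[\log2,\log3]$. Let $\Gamma(y,s)$ be the bounded solution of $\Gamma_s=\nu\Gamma_{yy}$ on the line with initial values $\Gamma_0$.

\emph{Step 2: the scales.} For a parameter $s_0\ge1$, set
\[
T=1-e^{-s_0}\,,\qquad\rho=e^{-\frac{m+1}{4m}s_0}\,,\qquad G=C_1e^{\frac{s_0}{2m}}\,.
\]
For a positive integer $\ell$, to be chosen last, let
\begin{align*}
D&=\big([-3,3]^2\setminus(-1,1)^2\big)\times[-2\ell,2\ell]^{n-2}\,,\\
\OO&=\big\{\rho^{-2}|x'-(2\rho,0)|^2+\ell^{-2}|x''|^2<1\big\}\,.
\end{align*}
Then $|D|/|\OO|=C(n)\rho^{-2}$ and $G^{m+1}=C_1^{m+1}\rho^{-2}$. In $\OO$ we have $\rho\le|x'|\le3\rho$, and so
\[
\lambda_0:=\fint_\OO b(\cdot,T)\dx\le C(m)\big(\rho^2e^{s_0}\big)^{\frac1{m-1}}=C(m)e^{\frac{s_0}{2m}}\,.
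\]
The number $\lambda_0$ is positive and independent of $\ell$. Since $|x'|\ge1$ in $D$, we can fix $C_1=C_1(n,m)\ge2$ so that \eqref{eq:volume} holds and
\begin{equation}\label{eq:room}
\frac{\kappa\lambda_0}{G}\le b(\cdot,0)\quad\text{in }D\,.
\end{equation}

If $\rho\le|x'|\le3\rho$, then every point of the support of $\Gamma_0$ is within distance $\frac{m+1}{4m}s_0+2$ of $\log|x'|$. The formula for the heat kernel gives
\[
\Gamma(\log|x'|,s_0)\ge\frac{c_1}{\sqrt{s_0}}\exp\Big(-\frac{(m+1)^2}{16m(m-1)}\,s_0\Big)
\]
with $c_1>0$ independent of $s_0$. As $G\rho^2=C_1e^{-s_0/2}$, we obtain
\[
\frac{\Gamma(\log|x'|,s_0)}{G|x'|^2}\ge\frac{c_1}{9C_1\sqrt{s_0}}\exp\Big(\frac{7m^2-10m-1}{16m(m-1)}\,s_0\Big)\,.
\]
The exponent is positive because $m>m_*$. We fix $s_0$ so large that
\begin{equation}\label{eq:gain}
|x'|^{-2}\,\Gamma(\log|x'|,s_0)\ge\frac{3G}{\kappa}\quad\text{for }\rho\le|x'|\le3\rho\,.
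\end{equation}

\emph{Step 3: barriers.} Let
\[
\zeta=|x'|^{-2}\big(\Gamma(y,s)-\varepsilon(1+s)-\varepsilon_1^2|x''|^2\big)\,,\qquad
W=\{|y|<Y,\ |x''|<1/\varepsilon_1\}\,.
\]
First we use \eqref{eq:gain} to choose $\varepsilon>0$ so small that
\begin{equation}\label{eq:gain2}
\zeta(x',0,T)\ge\frac{2G}{\kappa}\quad\text{for }\rho\le|x'|\le3\rho\,.
\end{equation}
Next we choose $Y>|\log\rho|+2$ so large that $\Gamma(\pm Y,s)\le\varepsilon/2$ for $0\le s\le s_0$. Finally we choose $\varepsilon_1>0$ with $2n\nu e^{2Y}\varepsilon_1^2<\varepsilon$. By \eqref{eq:linear}, and since $\Gamma\le1$,
\[
\mathcal L\zeta<0\ \text{ in }\overline W\times[0,T]\,,\qquad\zeta<0\ \text{ on }\partial W\times[0,T]\,,\qquad\zeta(\cdot,0)\le\chi_{\{2\le|x'|\le3\}}\,.
\]
On the compact set $\overline W\times[0,T]$ the function $b$ is smooth and positive, and
\[
(b\pm\eta\zeta)_t-\Delta(b\pm\eta\zeta)^m=\pm\eta\,\mathcal L\zeta+O(\eta^2)\,.
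\]
We can therefore fix $0<\eta<\kappa\lambda_0/G$ so that $b+\eta\zeta$ is a positive subsolution and $b-\eta\zeta$ is a positive supersolution in $W\times(0,T)$.

\emph{Step 4: truncation.} Let
\[
b_\ell(x)=b(x,0)\min\big(1,(\ell+1-|x|_\infty)_+\big)\,,
\]
which equals $b(\cdot,0)$ in $[-\ell,\ell]^n$. The solutions $S_tb_\ell$ increase with $\ell$ and lie below $b$. By (S3) and (S5) their limit is $b$, and by Dini's theorem the convergence is uniform in $\overline W\times[0,T]$. We fix $\ell$ so large that $W\subset[-\ell,\ell]^n$ and
\begin{equation}\label{eq:lateral}
S_tb_\ell\ge b+\eta\zeta\quad\text{on }\partial W\times[0,T]\,.
\end{equation}
Now define
\[
g=b_{2\ell}-\frac{\kappa\lambda_0}{G}\chi_D\,,\qquad\lambda_\pm=\lambda_0\pm\frac{\eta G}{\kappa}\,.
\]
Then $g\ge0$ by \eqref{eq:room}, $\lambda_->0$, and $g_{\lambda_\pm}=b_{2\ell}\pm\eta\chi_D$.

Let $a=(0,a'')$ with $|a''|\le\ell$. The function $b$ is invariant under translation by $a$, and $b_{2\ell}(\cdot+a)\ge b_\ell$. By \eqref{eq:lateral} and the properties of $\zeta$, the inequalities
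\[
(S_tg_{\lambda_+})(\cdot+a)\ge b+\eta\zeta\,,\qquad (S_tg_{\lambda_-})(\cdot+a)\le b-\eta\zeta
\]
hold on the parabolic boundary of $W\times(0,T)$. For the second one we have also used $S_tg_{\lambda_-}\le b$. By comparison they hold in $W\times(0,T]$. We evaluate them at the points $(x',0,T)$, use \eqref{eq:gain2}, and let $a$ vary. This gives
\[
S_Tg_{\lambda_+}\ge b(\cdot,T)+\frac{2\eta G}{\kappa}\,,\qquad S_Tg_{\lambda_-}\le b(\cdot,T)-\frac{2\eta G}{\kappa}\qquad\text{in }\OO\,.
\]
Taking averages over $\OO$ completes the proof.
\end{proof}

\section{Nonuniqueness for the Dirichlet problem}\label{sec:example}

The aim of this section is the following theorem.

\begin{theorem}\label{thm:example}
Let $n\ge2$ and $m>m_*$. There are continuous, compactly supported functions $0\le v\le u$ in $\R^{n+1}$ with $\nabla u^m,\nabla v^m\in L^2(\R^{n+1})$, such that the bounded open set $E=\{u>v\}$ is nonempty and both $u$ and $v$ are weak solutions of \eqref{eq:pme} in $E$.
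\end{theorem}

Note that $u=v$ on $\partial E$ by continuity.

We take the objects given by Lemma~\ref{lem:amp} and translate them, together with the lattice, so that $\OO=\{|Lx|<1\}$ for a matrix $L$. Let $Q$ be a cube made of lattice cubes which contains $D$ and the support of $g$. Set
\[
A=\max(3\sup g,\lambda_+)\,,\qquad
\varepsilon=\tfrac12\min\big(\psi(\lambda_+)-\lambda_+,\ \lambda_--\psi(\lambda_-)\big)\,,
\]
and let $\FF$ be the set of measurable functions $f$ with $0\le f\le A\chi_Q$.

We first describe an evolution in three stages. The function $f\in\FF$ evolves freely up to time $T$. Then a rapidly shrinking boundary removes everything outside $\OO$. After that the remainder evolves freely for a short time.

To be precise, use (S2) to fix $R>2$ such that $S_tf$ is supported in $\frac R2\overline\OO$ for all $f\in\FF$ and $0\le t\le T$. Given $\tau>0$, let $w$ be the function of Lemma~\ref{lem:cone} with initial values $S_Tf$ and speed $c=(R-1)/\tau$. Then $w(\cdot,\tau)$ vanishes outside $\OO$. For $\varphi\in C_0^\infty(\OO)$ with $0\le\varphi\le1$, the equation gives
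\[
\Big|\int_\OO w(\cdot,\tau)-S_Tf\dx\Big|\le A\int_\OO(1-\varphi)\dx+\tau A^m\int_\OO|\Delta\varphi|\dx\,.
\]
We fix first $\varphi$ and then $\tau$ so that the right hand side is at most $\varepsilon|\OO|$. By (S2) we can also fix $\sigma>0$ such that $S_t(A\chi_\OO)$ is supported in $2\overline\OO$ for $t\le\sigma$. With $T_1=T+\tau+\sigma$, define
\[
W[f](\cdot,t)=
\begin{cases}
S_tf\,,&0\le t\le T\,,\\
w(\cdot,t-T)\,,&T\le t\le T+\tau\,,\\
S_{t-T-\tau}\,w(\cdot,\tau)\,,&T+\tau\le t\le T_1\,.
\end{cases}
\]
This function has finite energy and takes values in $[0,A]$. It is continuous for $t>0$, and up to $t=0$ if $f$ is continuous. It vanishes on the closed set
\[
K_0=\{T\le t\le T+\tau,\ |Lx|\ge R-c(t-T)\}\,,
\]
and it is a weak solution in $\{0<t<T_1\}\setminus K_0$. Since the last stage conserves mass,
\begin{equation}\label{eq:mass}
\Big|\frac1{|\OO|}\int W[f](\cdot,T_1)\dx-\fint_\OO S_Tf\dx\Big|\le\varepsilon\quad\text{for all }f\in\FF\,.
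\end{equation}

The time interval $[-1,0]$ will be used to prepare the function $f$. Everything then takes place in the compact set
\[
\BB=\big(R\overline\OO\times[-1,T+\tau]\big)\cup\big(2\overline\OO\times[T+\tau,T_1]\big)\,,
\]
which has the shape of a bottle, with a wide body and a narrow neck. By a \emph{copy} of $\BB$ we mean its image under a map
\[
\Lambda_i(x,t)=\big(x_i+r_ix,\ G^{m-1}r_i^2(t-T_1)\big)\,,\qquad x_i\in\R^n,\ r_i>0\,.
\]
Each copy ends at time zero. We call $x_i+2r_i\overline\OO$ its \emph{top}. The associated scaling
\[
\TT_iu=G^{-1}\,u\circ\Lambda_i^{-1}
\]
maps weak solutions to weak solutions, and it multiplies the energy by $G^{-m-1}r_i^n$.

We have no control over the size of $R$. The next lemma shows that the tops can nevertheless be packed with a fixed density.

\begin{lemma}\label{lem:packing}
Let $P\subset\R^n$ be an open box and let $\delta>0$. There are finitely many pairwise disjoint copies of $\BB$ in $P\times(-1,0]$ such that the total measure of their tops differs from $|P|/2$ by at most $\delta$.
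\end{lemma}

\begin{proof}
Suppose that finitely many disjoint copies have been chosen, and let $P_0$ be the open set obtained by removing their tops from $P$. The necks have positive length in time. Hence there is $t_0\in(0,1)$ such that $P_0\times(-t_0,0]$ meets none of these copies.

For all small $r$, a lattice arrangement gives finitely many disjoint translates of $rR\overline\OO$ in $P_0$ with total measure at least $c(n)|P_0|$. If $r$ is small enough, the corresponding copies of $\BB$ lie in $P_0\times(-t_0,0]$, and each top has measure at most $\delta$. The new tops cover at least the fraction $c(n)(2/R)^n$ of $P_0$.

Starting with no copies and repeating this step, we cover more than half of $P$ after finitely many steps. It remains to add the copies one at a time and to stop as soon as the total measure of the tops exceeds $|P|/2$.
\end{proof}

Divide $Q$ into cubes $P$ of side $1/N$, where the integer $N$ is chosen below. Cut each $P$ into two open boxes $P'$ and $P''$ of equal measure. The boxes $P'$ will supply the function $g$, and the boxes $P''$ will supply the signal.

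Since $g\le A/3$, there is a smooth function $\beta$ with compact support in the union of the boxes $P'$ such that
\[
0\le\beta\le A\,,\qquad\int_P\beta\dx=\int_Pg\dx\quad\text{for every }P\,.
\]
For each $P\subset D$ we apply Lemma~\ref{lem:packing} to $P''$ with $\delta=|P|/N$. This gives a finite family of pairwise disjoint copies $\Lambda_i\BB$, which lie away from the support of $\beta$. They satisfy
\begin{equation}\label{eq:density}
\Big||\OO|\sum_{x_i\in P}r_i^n-\kappa|P|\Big|\le\frac{|P|}{N}\quad\text{for }P\subset D\,.
\end{equation}
Moreover, the tops are disjoint subsets of $D$, so that \eqref{eq:volume} yields
\begin{equation}\label{eq:energyfactor}
G^{-m-1}\sum_ir_i^n\le G^{-m-1}\frac{|D|}{2^n|\OO|}\le\frac12\,.
\end{equation}

Let $\HH$ be the set of measurable functions $h$ with $0\le h\le A\chi_{2\overline\OO}$. For $h\in\HH$ we define
\[
M(h)=\frac1{|\OO|}\int h\dx\,,\qquad
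f_h(x)=\beta(x)+\frac1G\sum_ih\Big(\frac{x-x_i}{r_i}\Big)\,,
\]
and
\[
\Psi(h)=W[f_h](\cdot,T_1)\,.
\]
The terms of $f_h$ have disjoint supports, so $f_h\in\FF$. Thus $\Psi$ maps $\HH$ into itself, and $\Psi(h)$ is a continuous function. By (S1) and Lemma~\ref{lem:cone}, the map $\Psi$ preserves order and is continuous in $L^1$.

\begin{lemma}\label{lem:fixed}
If $N$ is large enough, then $\Psi$ has two different fixed points $h_-\le h_+$.
\end{lemma}

\begin{proof}
For $h\in\HH$ we have $M(h)\le2^nA$. Hence $g_{M(h)}\le A/3+A/4$, and $g_{M(h)}\in\FF$. We claim that for large $N$
\begin{equation}\label{eq:homog}
\Big|\fint_\OO S_Tf_h\dx-\psi(M(h))\Big|\le\varepsilon\quad\text{for all }h\in\HH\,.
\end{equation}
If not, there are functions $h_N$ violating \eqref{eq:homog} along a sequence $N\to\infty$, and we may assume that $M(h_N)\to\lambda$. By \eqref{eq:density}, the averages of $f_{h_N}$ and $g_{M(h_N)}$ over each cube $P$ differ by at most $2^nA/N$. Both sequences are bounded, and so both converge to $g_\lambda$ weakly in $L^2$. They then converge strongly in $H^{-1}(B)$, where $B$ is a ball containing $R\overline\OO$. By (S4), the bounded sequences $S_Tf_{h_N}$ and $S_Tg_{M(h_N)}$ converge weakly in $L^2$ to the same limit $S_Tg_\lambda$. This is a contradiction.

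Fix $N$ so that \eqref{eq:homog} holds. Together with \eqref{eq:mass} it gives
\[
|M(\Psi(h))-\psi(M(h))|\le2\varepsilon\,.
\]
By the choice of $\varepsilon$ and the monotonicity of $\psi$, both of the sets $\{M\le\lambda_-\}$ and $\{M\ge\lambda_+\}$ are invariant under $\Psi$. The first contains the least element $0$ of $\HH$, and the second contains the greatest element $A\chi_{2\overline\OO}$. The iterates $\Psi^j(0)$ increase to a limit $h_-$, and the iterates $\Psi^j(A\chi_{2\overline\OO})$ decrease to a limit $h_+\ge h_-$. These limits are fixed points by the continuity of $\Psi$ in $L^1$, and $M(h_-)\le\lambda_-<\lambda_+\le M(h_+)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $h$ be one of the fixed points. It is continuous, since it lies in the range of $\Psi$. Hence $f_h$ is continuous as well.

\emph{Step 1: assembling the copies.} Let $X$ be the set of functions $u:\R^n\times(-\infty,T_1]\to[0,A]$ which vanish outside $\BB$, with the supremum metric. For $u\in X$ put
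\[
\JJ u=
\begin{cases}
(1+t)_+\,\beta(x)+\sum_i\TT_iu\,,&t<0\,,\\
W[f_h]\,,&0\le t\le T_1\,.
\end{cases}
\]
The terms in the first line have disjoint supports contained in $Q\times[-1,0]$. Thus $\JJ$ maps $X$ into itself, and it is a contraction with constant $1/G$. Let $u_h$ be its fixed point.

Consider the closed subset $X_0$ of $X$ which consists of the continuous functions with $u(\cdot,T_1)=h$. It is nonempty, since it contains the function equal to $(1+t)_+f_h$ for $t<0$ and to $W[f_h]$ for $t\ge0$. If $u\in X_0$, then the first line in the definition of $\JJ u$ tends to $f_h$ as $t\uparrow0$, and $\JJ u(\cdot,T_1)=\Psi(h)=h$. Hence $X_0$ is invariant under $\JJ$, and $u_h$ is continuous.

\emph{Step 2: the energy.} Write $\II(u)=\int_{\{t<T_1\}}|\nabla u^m|^2\dxdt$. By the disjointness of the supports and \eqref{eq:energyfactor},
\[
\II(\JJ u)=\II(\JJ0)+G^{-m-1}\sum_ir_i^n\,\II(u)\le\II(\JJ0)+\tfrac12\II(u)\,.
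\]
Here $\II(\JJ0)<\infty$. Thus the iterates $\JJ^j0$ have energy at most $2\,\II(\JJ0)$. They converge uniformly to $u_h$, and so $\II(u_h)<\infty$.

\emph{Step 3: the equation.} Let $u=u_{h_+}$ and $v=u_{h_-}$. Comparing the iterates $\JJ^j0$ for the two fixed points, we see that $v\le u$. Also $u\not\equiv v$, because $f_{h_+}\ne f_{h_-}$. We prove by induction that $u$ and $v$ are weak solutions in the open sets
\[
E_j=\{t<T_1,\ u-v>AG^{-j}\}\,,\qquad j=0,1,2,\ldots
\]
The set $E_0$ is empty. Suppose that the claim holds for $E_j$, and let $z_0=(x_0,t_0)\in E_{j+1}$.

If $t_0>0$, then $z_0\notin K_0$, since $u(z_0)>0$. So $u=W[f_{h_+}]$ and $v=W[f_{h_-}]$ are weak solutions near $z_0$.

If $t_0\le0$, then $z_0$ lies in one of the copies $\Lambda_i\BB$, because $u=v=(1+t)_+\beta$ in the rest of $\{t\le0\}$. In a neighborhood of $z_0$ relative to $\{t\le0\}$ we then have $u=\TT_iu$ and $v=\TT_iv$. When $t_0<0$, it follows that $\Lambda_i^{-1}z_0\in E_j$, and the induction hypothesis applies. When $t_0=0$, we note that $\TT_iu$ and $\TT_iv$ are weak solutions in the strip $-G^{m-1}r_i^2\sigma<t<0$, while $u$ and $v$ are weak solutions in the strip $0<t<T$. Being continuous and of finite energy, $u$ and $v$ are then weak solutions in a full neighborhood of $z_0$. This completes the induction.

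\emph{Step 4: compact support.} Finally we redefine $u$ and $v$ for $t>T+\tau$, leaving them unchanged at earlier times. In place of the third stage of $W[f_{h_\pm}]$, we let the second stage continue for all later times, as Lemma~\ref{lem:cone} allows. The resulting functions are ordered, continuous and compactly supported in $\R^{n+1}$, and they have finite energy. For $t>T$ they are weak solutions inside the shrinking cone and vanish outside it. Together with Step~3, this shows that both are weak solutions in $\{u>v\}$.
\end{proof}

The example can be put in the setting $\Omega_T\setminus K$ of \cite{AL}. After a translation in time, take a closed box which contains the support of $u$ in its interior and lies in a smooth cylinder $\Omega_T=\Omega\times(0,T)$. Let $K$ be this box with $E$ removed. Then $K$ is compact, $u$ and $v$ are weak solutions in $\Omega_T\setminus K$ with $u^m,v^m\in L^2(0,T;H^1_0(\Omega))$, and they agree on $K$ and on the parabolic boundary of $\Omega_T$. Of the assumptions made in \cite{AL}, only the positivity of $v$ on $K$ is missing.

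Theorems~\ref{thm:comparison} and~\ref{thm:example} together give the characterization announced in the introduction.

\begin{theorem}
Let $n\ge2$ and $m>1$. The following statements are equivalent.
\begin{enumerate}
\item If $E\subset\R^{n+1}$ is bounded and open, $u,v\in C(\overline E)$ are nonnegative weak solutions of finite energy in $E$, and $u\le v$ on $\partial E$, then $u\le v$ in $E$.
\item In every bounded open set $E\subset\R^{n+1}$, a nonnegative weak solution $u\in C(\overline E)$ of finite energy is determined by its values on $\partial E$.
\item $m\le(5+4\sqrt2)/7$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem~\ref{thm:comparison} shows that (3) implies (1), and (1) clearly implies (2). If (3) fails, then so does (2), by Theorem~\ref{thm:example}.
\end{proof}

\end{document}
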